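\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}

\title{The Hilbert Property from a single abelian fibration}
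\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Demeio deduced the Hilbert Property of a surface from the presence of two elliptic fibrations. We treat varieties that have only one fibration. Both the base, which is rational, and the fibres, which are abelian varieties, may have any dimension.

Assuming that Tate--Shafarevich groups are finite, we show that two conditions on the degenerations of the fibration give the Hilbert Property over a finite extension, up to isogeny. No isogeny is needed when the monodromy is absolutely irreducible modulo every prime.

The result applies to all non-isotrivial elliptic fibrations with a section over a rational base, to the moduli spaces $\overline{M}_{1,n}$, and to Kummer varieties of every dimension.
\end{abstract}

\section{Introduction}

A geometrically integral variety $X$ over a number field $K$ has the \emph{Hilbert Property} (HP) if $X(K)$ is not thin. It has the \emph{potential} HP if it has the HP over a finite extension of $K$. Corvaja and Zannier \cite{CZ} proved that a smooth projective variety with the HP is algebraically simply connected. Their question about the converse, combined with Campana's conjecture on special varieties \cite{Campana}, gives the following prediction (see \cite[Conjecture 1.7]{CDJLZ} and the survey \cite{FJ}).

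\begin{conjecture}[Campana, Corvaja--Zannier]\label{conj}
A smooth projective variety over a number field that is special and geometrically simply connected has the potential HP.
\end{conjecture}

Demeio \cite{Demeio} proved the HP for surfaces with at least two elliptic fibrations and Zariski-dense rational points, provided that the complement of the common vertical curves is simply connected. Gvirtz-Chen and Mezzedimi \cite{GM} deduced Conjecture \ref{conj} for K3 surfaces with two elliptic fibrations. In higher dimension there are results on Kummer varieties of hyperelliptic Jacobians \cite{GH} and on generalized Kummer varieties \cite{Xu}.

The conjecture also covers varieties with just one fibration, such as elliptic surfaces of Kodaira dimension $1$. There, the points that the group law produces from finitely many sections and multisections form a thin set, so another source of points is needed. We obtain one from the following standard hypothesis.

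\begin{itemize}
\item[(H)] The Tate--Shafarevich group of every abelian variety over a number field is finite.
\end{itemize}

By an \emph{abelian fibration} over $K$ we mean an abelian scheme $\cA\to U$ of relative dimension $g\ge1$, where $U\subset\PP^m_K$ is a dense open subset and $m\ge1$. We say that $\cA$ has the HP if its total space does.

\begin{definition}\label{def:conditions}
An abelian variety over $\overline{\Q}$ is \emph{odd} if its semistable reduction at some finite place has odd toric rank. Let $\cA\to U$ be an abelian fibration.
\begin{enumerate}
\item $\cA$ is \emph{of odd type} if each simple isogeny factor of $\cA$ over $U_{\Kb}$ has an odd fibre over at least one point of $U(\Kb)$.
\item $\cA$ has \emph{no narrow torsion} if there is a line $\Lambda\subset\PP^m_{\Kb}$ meeting $U$ with the following property. For every $\cA'$ isogenous to $\cA$ over $U_{\Kb}$, every non-zero torsion section of $\cA'$ meets a non-identity component of some fibre of the N\'eron model of $\cA'$ over $\Lambda$.
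\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Assume \textup{(H)}. Let $\cA$ be an abelian fibration over a number field $K$, of odd type and with no narrow torsion. Then there are a finite extension $L/K$ and an abelian fibration isogenous to $\cA_L$ that has the HP over $L$.
\end{theorem}

\begin{theorem}\label{thm:irreducible}
Assume \textup{(H)}. Let $\cA\to U$ be an abelian fibration of odd type over a number field $K$. Suppose that $\pi_1(U_{\Kb})$ acts absolutely irreducibly on $\cA[\ell]$ for every prime $\ell$. Then $\cA$, and every fibre power $\cA\times_U\dots\times_U\cA$, has the potential HP.
\end{theorem}

Under (H), these theorems give the potential HP for:
\begin{itemize}
\item every non-isotrivial elliptic fibration with a section over a rational base, up to isogeny;
\item every smooth Weierstrass fibration over $\PP^m$ with non-constant $j$-invariant, whether rationally connected, Calabi--Yau or of Kodaira dimension $m$;
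\item every fibration in del Pezzo surfaces of degree $1$ over a rational base, unless its anticanonical curves all have $j=0$;
\item the moduli spaces $\overline{M}_{1,n}$ for all $n$;
\item the Kummer variety of every abelian variety with odd simple factors, up to isogeny.
\end{itemize}

The proof has two steps. In Section \ref{sec:ranks} we find one number field over which many fibres have rank as large as we like. This is the only use of (H). The idea of forcing rank growth in dihedral extensions is due to Mazur and Rubin \cite{MR} and to T.~and V.~Dokchitser \cite{DD}. Parity has long been used to prove Zariski density on elliptic surfaces, for instance in \cite{Manduchi,VA}, and rank jumps were related to thin sets by Loughran and Salgado \cite{LS}.

In Section \ref{sec:HP} we prove unconditionally that large rank gives the HP. Covers that are ramified on the fibres are handled by the theorem of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}. The difficulty lies in the covers that are \'etale on the fibres, which Demeio removes with his second fibration. We show that local conditions remove all but a controlled number of them. If the remaining ones obstructed the HP throughout an isogeny class, they would produce an endomorphism whose cokernel on the Mordell--Weil group is too small for the rank.

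These results do not settle Conjecture \ref{conj}. They depend on (H), they need a section, and in Theorem \ref{thm:main} we cannot say which member of the isogeny class has the HP.

\section{Background}\label{sec:background}

\paragraph{Notation}
We write $K_v$ for the completion of $K$ at a place $v$, and $\cA_b$ for the fibre of $\cA$ over $b$. A finite place has \emph{degree one} if the completion is $\Q_p$ for some $p$. A \emph{cover} is a finite surjective morphism of normal integral varieties. For an odd prime $p$, we write $D_p$ for the dihedral group of order $2p$.

Since $U$ is smooth and the characteristic is zero, the isogenies, isogeny factors and polarizations of the generic fibre of $\cA\to U$ extend over $U$. An isogeny is \emph{minimal} if its kernel is a simple Galois module. Its degree is then a power of a prime.

\paragraph{Hilbert Property}
A subset of $X(K)$ is \emph{thin} if it lies in the union of a proper closed subset and of finitely many sets $\pi(Y(K))$, where $Y$ is integral and $\pi\colon Y\to X$ is dominant and generically finite of degree $>1$. The HP is a birational invariant. It passes from $X$ to $X'$ along a dominant map $X\to X'$ with geometrically integral generic fibre, because preimages of thin sets under such a map are thin.

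\begin{theorem}\label{thm:HIT}
Let $L/K$ be a finite extension of number fields, let $T\subset\PP^m(L)$ be thin, and let $S$ be a finite set of places of $K$. Then $\PP^m(K)\setminus T$ is dense in $\prod_{v\in S}\PP^m(K_v)$.
\end{theorem}
\begin{proof}
Combine \cite[Proposition 3.2.1 and Theorem 3.5.3]{SerreTopics} with weak approximation.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.3]{CDJLZ}}]\label{thm:CDJLZ}
Let $A$ be an abelian variety over a number field $L$, let $\Gamma\subset A(L)$ be a Zariski-dense subgroup, and let $Y_1,\dots,Y_n\to A$ be ramified covers. Then there is a coset of a finite index subgroup of $\Gamma$ none of whose points lifts to any $Y_i(L)$.
\end{theorem}

\paragraph{Abelian varieties}
We use the following known facts.
\begin{itemize}
\item[(A1)] Over a finitely generated field of characteristic zero, an isogeny class of abelian varieties contains finitely many isomorphism classes \cite{Faltings}.
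\item[(A2)] Let $\cC\to U$ be an abelian fibration over a number field $L$ with simple generic fibre. Then $\cC_b$ is simple over $L$ for all $b\in U(L)$ outside a thin set. Indeed, outside a thin set, specialization preserves the image of the $2$-adic Galois representation \cite[\S10.6]{SerreMW}. By the Tate conjecture \cite{Faltings} it then preserves the endomorphism algebra.
\item[(A3)] Let $\cC\to U$ be an abelian scheme over a $p$-adic field $k$, and let $\ell\neq p$. The isomorphism class of the Galois representation $V_\ell(\cC_b)$ is locally constant in $b\in U(k)$ \cite{Kisin}. In particular, split semistable reduction with a given toric rank is an open condition on $b$.
\end{itemize}

Let $C$ be an abelian variety of dimension $g$ over $K$, with a non-zero invariant $g$-form $\omega$. For a finite extension $E/K$, the Birch--Swinnerton-Dyer quotient is
\[
B(E)=\frac{\Reg(C/E)\,|\Sha(C/E)|}{|C(E)_{\rm tors}|\,|C^\vee(E)_{\rm tors}|\,|\Delta_E|^{g/2}}\prod_w\gamma(E_w).
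\]
At a finite place, $\gamma(E_w)=c_w\,|\omega/\omega_w^\circ|_w$, where $c_w$ is the Tamagawa number and $\omega_w^\circ$ is a N\'eron form. At an infinite place, $\gamma(E_w)$ is the period of $\omega$. The next theorem follows from the invariance of $B$ under isogeny and Weil restriction, due to Cassels, Tate and Milne.

\begin{theorem}[{\cite[Theorem 2.3]{DD}}]\label{thm:BSD}
Assume \textup{(H)}. If $\bigoplus_i\operatorname{Ind}_{E_i/K}\mathbf 1\cong\bigoplus_j\operatorname{Ind}_{E'_j/K}\mathbf 1$ as Artin representations, then $\prod_iB(E_i)=\prod_jB(E'_j)$.
\end{theorem}

\paragraph{Local fields}
Saltman \cite[Theorems 3.5 and 5.9]{Saltman} proved that Galois $D_p$-algebras over finitely many completions of $K$ always come from one Galois $D_p$-algebra over $K$. We also need a standard consequence of the Ax--Kochen--Ershov theorem \cite{AK}.

\begin{lemma}\label{lem:AK}
Let $Y\to V$ be a morphism of varieties over a number field $L$. Suppose that $Y(L_w)\to V(L_w)$ is surjective for all but finitely many places $w$ of degree one. Let $k\supset L$ be a non-principal ultraproduct of the residue fields of these places. Then $Y(k((t)))\to V(k((t)))$ is surjective.
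\end{lemma}
\begin{proof}
The corresponding ultraproduct of the $L_w$ is henselian, with residue field $k$ of characteristic zero and with a $\Z$-group as value group. Choose in it a coefficient field containing $L$ and a uniformizer $t$. By Ax--Kochen--Ershov, this field and $k((t))$ are both elementary extensions of the henselization of $k(t)$. Surjectivity is a first order statement with parameters in $L$.
\end{proof}

\section{Large ranks over a fixed number field}\label{sec:ranks}

We assume (H) throughout this section. The following lemma is a form of the dihedral parity formula of \cite{DD,MR}. We prove it because our polarizations need not be principal.

\begin{lemma}\label{lem:parity}
Let $C/K$ be an abelian variety with a polarization of degree prime to the odd prime $p$, and let $F/K$ be a Galois extension with group $D_p$. Let $v_0\nmid p$ be a finite place where $C$ has split semistable reduction of toric rank $\tau$. Suppose that every other place with decomposition group $D_p$ is prime to $p$ and of good reduction for $C$.

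If $\rk C(F)=\rk C(K)=r$, then
\[
r\equiv
\begin{cases}
\tau \pmod 2&\text{if the decomposition group at $v_0$ is $D_p$,}\\
0\pmod 2&\text{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $E_2$ and $E_p$ be subfields of $F$ of degree $2$ and $p$ over $K$. For a function $f$ on the intermediate fields, put
\[
f(\Theta)=\frac{f(F)\,f(K)^2}{f(E_2)\,f(E_p)^2}.
\]
The \'etale algebras $F\times K\times K$ and $E_2\times E_p\times E_p$ have the same permutation character. So $B(\Theta)=1$ by Theorem \ref{thm:BSD}. We compute the parity of $\ord_p$ on each factor of $B(\Theta)$.

The discriminants cancel, by the conductor-discriminant formula. The polarization identifies $C(E)\otimes\Z_p$ with $C^\vee(E)\otimes\Z_p$, so the torsion terms have even order at $p$. It also turns the Cassels--Tate pairing into a perfect antisymmetric pairing on $\Sha(C/E)[p^\infty]$ (see \cite{PS}). As $p$ is odd, this group has square order.

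Since the rank does not grow, we have
\[
\Reg(C/E)=\frac{[E:K]^r\Reg(C/K)}{i_E\,i_E^\vee}.
\]
Here $i_E$ is the index of $C(K)/{\rm tors}$ in $C(E)/{\rm tors}$, and $i_E^\vee$ is the same index for $C^\vee$. The two indices have the same order at $p$. Hence $\Reg(\Theta)$ is rational, and $\ord_p\Reg(\Theta)\equiv r\pmod 2$.

It remains to consider the local factors above each place $v$ of $K$. If the decomposition group at $v$ is not $D_p$, it is cyclic. A finite set with an action of a cyclic group is determined by its character. So the two \'etale algebras above become isomorphic over $K_v$, and the factors cancel. This covers all infinite places.

If the decomposition group is $D_p$, then $v\nmid p$, so only Tamagawa numbers can contribute to $\ord_p$. They are $1$ unless $v=v_0$. Suppose then that $v=v_0$. The inertia group has cyclic quotient, so it contains the subgroup of order $p$, and $F/E_2$ is totally ramified above $v_0$. For split semistable reduction, the Tamagawa number is the discriminant of the monodromy pairing on a lattice of rank $\tau$. It is therefore multiplied by $p^\tau$ from $E_2$ to $F$. The fields $K$ and $E_p$ contribute squares, so $v_0$ contributes $\tau$ modulo $2$.
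\end{proof}

\begin{proposition}\label{prop:rank}
Let $\cC_1,\dots,\cC_s\to U$ be abelian fibrations over $K$, each having an odd fibre. There is a finite extension $K'/K$ with the following property. For every $N$ there are a finite solvable extension $L/K'$, a finite set $S$ of places of $K'$, and a non-empty open subset $\Omega\subset\prod_{v\in S}U(K'_v)$, such that
\[
\rk\cC_{i,b}(L)\ge N\qquad\text{for all $i$ and all }b\in U(K')\cap\Omega.
\]
\end{proposition}

\begin{proof}
Fix a polarization of each $\cC_i$. By hypothesis there are a finite extension $k_i$ of a non-archimedean completion of $K$ and a point $b_i\in U(k_i)$ such that $\cC_{i,b_i}$ has split semistable reduction of odd toric rank. Let $q_i$ be the size of the residue field of $k_i$.

Infinitely many primes divide the numbers $q_i^{2^n}+1$. After an unramified extension of $k_i$ of $2$-power degree, we may thus assume that $q_i+1$ has an odd prime factor $p_i$ that does not divide the degree of the polarization. Then $k_i$ has a $D_{p_i}$-extension, obtained by adjoining $\mu_{p_i}$ and a $p_i$-th root of a uniformizer. By Krasner's lemma and weak approximation, there is a finite extension $K'/K$ with distinct places $v_1,\dots,v_s$ such that $K'_{v_i}\cong k_i$ over $K$.

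Let $S_0$ be a finite set of places of $K'$ that contains the infinite places, the $v_i$, and the places above the $p_i$. Take it large enough that, for each $v\notin S_0$, all the $\cC_{i,b}$ have good reduction for $b$ in some non-empty open subset of $U(K'_v)$.

For each $i$, we use Saltman's theorem to choose $D_{p_i}$-extensions
\[
F_{i1},F'_{i1},\dots,F_{iN},F'_{iN}
\]
of $K'$ as follows. Each $F'_{ij}$ splits completely at all places of $S_0$. Each $F_{ij}$ splits completely at the places of $S_0\setminus\{v_i\}$ and has decomposition group $D_{p_i}$ at $v_i$. We also arrange that these are linearly disjoint fields. To do so, choose them one at a time, and each time prescribe Frobenius elements of order $2$ and $p_i$ at two new places that split completely in the fields already chosen.

Let $L$ be the compositum of all these fields, and let $S$ consist of $S_0$ and the places that ramify in $L$. Define $\Omega$ by two conditions:
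\begin{itemize}
\item at $v_i$, the fibre $\cC_{i,b}$ has split semistable reduction of odd toric rank;
\item at each place of $S\setminus S_0$, all the $\cC_{i,b}$ have good reduction.
\end{itemize}
This set is non-empty, and it is open by (A3).

Let $b\in U(K')\cap\Omega$ and $C=\cC_{i,b}$. Lemma \ref{lem:parity} applies to both $F_{ij}$ and $F'_{ij}$, with $v_0=v_i$. If the rank of $C$ grew in neither field, then $\rk C(K')$ would be both odd and even. So for each $j$, one of the two fields carries a non-torsion point of $C$ with trace zero to $K'$. By linear disjointness, the Galois representations generated by these $N$ points have no common constituents. The points are therefore independent in $C(L)$.
\end{proof}

\section{Abelian fibrations with the Hilbert Property}\label{sec:HP}

Let $\cA\to U$ be an abelian fibration over $K$ with no narrow torsion, and let $\Lambda$ be a line as in Definition \ref{def:conditions}. After a finite extension of $K$ we may assume the following.
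\begin{itemize}
\item[($*$)] The line $\Lambda$ and the points of $\Lambda\setminus U$ are defined over $K$. Moreover, $\cA$ is isogenous to $\prod_{i=1}^s\cC_i^{n_i}$, where the $\cC_i$ are simple and pairwise non-isogenous over $U_{\Kb}$.
\end{itemize}
Suppose that $\pi_1(U_{\Kb})$ is topologically generated by $d$ elements, and put
\[
c=2gd+96g^3,\qquad e=c+2g+2.
\]
These constants do not change when $K$ is enlarged. The following criterion does not use (H).

\begin{proposition}\label{prop:criterion}
Let $L/K$ be a finite extension, $S$ a finite set of places of $K$, and $\Omega\subset\prod_{v\in S}U(K_v)$ a non-empty open subset. Suppose that $\rk\cC_{i,b}(L)\ge 2ge$ for all $i$ and all $b\in U(K)\cap\Omega$. Then some abelian fibration isogenous to $\cA_L$ has the HP over $L$.
\end{proposition}

We first study the covers that are \'etale on the fibres. Let $\varphi\colon\cA''\to\cA'$ be a minimal isogeny between abelian schemes isogenous to $\cA_L$ over $U_L$. Its kernel $M$ is a vector space over some $\F_\ell$, of dimension at most $2g$.

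A class $\alpha\in H^1(L(\PP^m),M)$ extends to a dense open subset $V\subset U_L$. Twisting $\varphi$ by $\alpha$ gives a finite \'etale map $Y^\alpha\to\cA'|_V$, where $Y^\alpha\to V$ is a torsor under $\cA''$. Let $b$ be a point of $V$ over a field $k$. The following are equivalent:
\begin{itemize}
\item $Y^\alpha_b$ has a $k$-point;
\item $\alpha(b)$ lies in the image of the connecting map $\cA'_b(k)\to H^1(k,M_b)$;
\item $\alpha(b)$ maps to zero in $H^1(k,\cA''_b)$.
\end{itemize}
When they hold, the image of $Y_b^\alpha(k)$ in $\cA'_b(k)$ is a coset of $\varphi(\cA''_b(k))$.

\begin{definition}
The class $\alpha$ is \emph{persistent} if $Y^\alpha(L_w)\to V(L_w)$ is surjective for all but finitely many places $w$ of $L$ of degree one.
\end{definition}

Since $Y^\alpha\to V$ is proper, the image of $Y^\alpha(L_w)$ is closed in $V(L_w)$. So the definition does not depend on $V$. By the equivalences above, the persistent classes form a subgroup. The point of the next lemma is that its exponent depends neither on $L$ nor on $\varphi$.

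\begin{lemma}\label{lem:persistent}
There are at most $\ell^{\,c}$ persistent classes in $H^1(L(\PP^m),M)$.
\end{lemma}

\begin{proof}
We bound the image and the kernel of the restriction to $\Kb(\PP^m)$.

\emph{The image.} Let $\alpha$ be persistent. Suppose that it is ramified along a prime divisor $Z$ of $U_{\Kb}$. Take an arc $\beta\in U(\Kb[[t]])$ transverse to $Z$ at a general point. Its generic point lies in $V$, and $\alpha(\beta)\ne0$ in $H^1(\Kb((t)),M)$.

Choose an ultrafilter on the places of $L$ of degree one which contains, for each finite Galois extension of $L$, every cofinite set of places that split completely in it. The field $k$ of Lemma \ref{lem:AK} then contains $\Kb$. By that lemma, $\alpha(\beta)$ comes from a point of $\cA'_\beta(k((t)))$. This point extends to $k[[t]]$, and its preimage under $\varphi$ is finite \'etale over $k[[t]]$. So $\alpha(\beta)$ vanishes over $\overline k((t))$. This is a contradiction, because $\overline k((t))$ and $\Kb((t))$ have the same absolute Galois group.

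By purity of the branch locus, the restriction of $\alpha$ therefore lies in $H^1(\pi_1(U_{\Kb}),M)$. This space has dimension at most $2gd$.

\emph{The kernel.} The kernel of the restriction is $H^1(L,M^0)$, where $M^0$ is the submodule fixed by $\pi_1(U_{\Kb})$. As $M$ is simple, $M^0$ is $0$ or $M$, and we may assume that $M^0=M$. Then $M$ is a simple $\Gal(\Kb/L)$-module, and its elements are torsion sections of $\cA''$ over $U_{\Kb}$.

Fix $x\in M\setminus\{0\}$. As there is no narrow torsion, $x$ has non-zero image in the geometric component group of the N\'eron model of $\cA''$ at some point $z\in\Lambda\setminus U$. Let $\Phi$ be the $\ell$-primary part of this component group. The identity component is $\ell$-divisible, so $\Phi[\ell]$ is a subquotient of $\cA''[\ell]$, and $\Phi$ has rank at most $2g$. Let $L_1/L$ be the Galois extension cut out by the action on $M\times\Phi$. We claim that every persistent $\alpha\in H^1(L,M)$ vanishes over $L_1$.

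If not, $\alpha$ restricts to a non-zero equivariant homomorphism $\Gal(\Kb/L_1)\to M$. This homomorphism is surjective because $M$ is simple, so it sends some $\sigma$ to $x$. By Chebotarev's theorem, infinitely many places of degree one have Frobenius conjugate to $\sigma$ in the finite extension of $L$ that it defines. Let $k$ be a non-principal ultraproduct of their residue fields. For a suitable embedding $\Kb\subset\overline k$, the Frobenius generator of $\Gal(\overline k/k)$ acts trivially on $M\times\Phi$, and $\alpha$ sends it to $x$. Hence the image of $\alpha$ in $H^1(k,\Phi)$ is non-zero.

Let $t$ be a coordinate on $\Lambda$ centred at $z$, and let $\beta\in U(k((t)))$ be the resulting point. N\'eron models commute with this change of base, so reduction gives an equivariant map $\cA''_\beta(k((t))^{\rm nr})\to\Phi$. Thus $\alpha$ has non-zero image in
\[
H^1\bigl(\Gal(\overline k/k),\cA''_\beta(k((t))^{\rm nr})\bigr)\subset H^1\bigl(k((t)),\cA''_\beta\bigr).
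\]
This contradicts Lemma \ref{lem:AK}, applied with $V=U$, and proves the claim.

The persistent classes in the kernel therefore lie in $H^1(\Gal(L_1/L),M)$. This space injects into $H^1(P,M)$, where $P$ is an $\ell$-Sylow subgroup. The group $P$ acts faithfully on an abelian $\ell$-group of rank $n\le4g$. Automorphisms of such a group lift to $\Z_\ell^n$, so $P$ is a quotient of a closed pro-$\ell$ subgroup of ${\rm GL}_n(\Z_\ell)$. Closed subgroups of $1+\ell^2{\rm M}_n(\Z_\ell)$ need at most $n^2$ generators \cite[Theorem 5.2]{DDMS}, and $\ell$-subgroups of ${\rm GL}_n(\Z/\ell^2)$ need at most $2n^2$. So $P$ has at most $48g^2$ generators, and $\dim H^1(P,M)\le96g^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
By (A1), there are only finitely many abelian schemes $\cA_1,\dots,\cA_h$ isogenous to $\cA_L$ over $U_L$, up to isomorphism. Suppose that every $\cA_i(L)$ is thin. For each $i$, choose a proper closed subset $Z_i\subset\cA_i$ and finitely many covers $Y\to\cA_i$ of degree $>1$ that account for all of $\cA_i(L)$. The generic fibre of $Y\to U_L$ is of one of three types:
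\begin{enumerate}
\item[(a)] not geometrically integral;
\item[(b)] geometrically integral and ramified over the generic fibre of $\cA_i$;
\item[(c)] geometrically integral and \'etale over the generic fibre of $\cA_i$.
\end{enumerate}
In case (c), the Serre--Lang theorem shows that $Y$ is generically a twist of an isogeny. Replacing $Y$ by an intermediate cover can only enlarge the image of its rational points. So we may assume that $Y=Y^\alpha$ for a minimal isogeny onto $\cA_i$.

\emph{Choice of a fibre.} There is a thin set $T\subset\PP^m(L)$, containing the $L$-points outside $U$, such that the following hold for $b\notin T$.
\begin{itemize}
\item All the classes $\alpha$ are defined at $b$, and $Z_i$ does not contain $\cA_{i,b}$.
\item For $Y$ of type (a), $Y_b(L)$ is empty. This is because, over a dense open subset, $Y\to U_L$ factors through a cover of degree $>1$ of the base.
\item For $Y$ of type (b), $Y_b$ is normal, geometrically integral and ramified over $\cA_{i,b}$.
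\item Each $\cC_{j,b}$ is simple over $L$. This is (A2).
\end{itemize}
For each non-persistent class $\alpha$ in our list, there are infinitely many places $w$ of degree one such that $Y^\alpha_b(L_w)=\emptyset$ for $b$ in a non-empty open subset of $U(L_w)$. Here $L_w=K_v$ for the place $v$ below $w$. Choose one such $w$ for each non-persistent $\alpha$, so that the places $v$ are distinct and lie outside $S$.

By Theorem \ref{thm:HIT}, there is a point $b\in U(K)\cap\Omega$ outside $T$ that lies in all these open sets. Put $\Gamma_i=\cA_{i,b}(L)$. The $\cC_{j,b}$ are simple over $L$ and have positive rank, so $\Gamma_i$ is Zariski-dense in $\cA_{i,b}$. Every point of $\Gamma_i$ lies in $Z_i$, or lifts to a cover of type (b), or lifts to a cover $Y^\alpha$ with $\alpha$ persistent.

\emph{An isogeny of small index.} For an isogeny $\varphi\colon\cA_j\to\cA_i$, put $I(\varphi)=[\Gamma_i:\varphi(\Gamma_j)]$. We claim that each $\cA_i$ is the target of a minimal isogeny $\varphi$, of degree a power of some prime $\ell$, with
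\begin{equation}\label{eq:small}
I(\varphi)<\ell^{\,e}\le(\deg\varphi)^{e}.
\end{equation}

Suppose that this fails for $\cA_i$. The minimal isogenies of $\ell$-power degree onto $\cA_i$ correspond to the maximal submodules of $\cA_i[\ell]$. These correspond to the simple submodules of the dual, each of which is generated by one element. So there are at most $\ell^{2g}$ of them. By Lemma \ref{lem:persistent}, each has at most $\ell^c$ persistent classes. Each persistent class accounts for at most one coset in $\Gamma_i$, of index at least $\ell^e$. The finitely many cosets that occur thus have total density at most
\[
\sum_\ell \ell^{\,2g+c-e}=\sum_\ell\ell^{-2}<1.
\]
Hence some coset $x+\Gamma'$ of finite index in $\Gamma_i$ is disjoint from all of them.

Apply Theorem \ref{thm:CDJLZ} to $\Gamma'$ and to the covers of type (b), translated by $-x$. We obtain a coset of finite index inside $x+\Gamma'$ whose points lift to none of our covers. This coset is Zariski-dense, so it is not contained in $Z_i$. This contradiction proves the claim.

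\emph{A cycle of isogenies.} Start from $\cA_1$ and repeatedly pass to the source of an isogeny satisfying \eqref{eq:small}. Some $\cA_i$ must occur twice. Let $\psi\in\End(\cA_i)$ be the composite of the isogenies along this cycle. It has degree $>1$. Since $I$ is submultiplicative,
\begin{equation}\label{eq:cycle}
I(\psi)<(\deg\psi)^e.
\end{equation}

The algebra $\End(\cA_i)\otimes\Q$ is a product of simple algebras $R_1,\dots,R_s$, one for each $\cC_j$. Let $g_j$ be the relative dimension of $\cC_j$, and let $r_j=\rk\cC_{j,b}(L)$. The $R_j$-component of $H_1(\cA_{i,b}(\mathbb C),\Q)$ has dimension $2g_jn_j$, and the $R_j$-component of $\Gamma_i\otimes\Q$ has dimension $r_jn_j$.

Let $\delta_j$ be the absolute value of the determinant of $\psi$ on the first of these components. The $\delta_j$ are positive integers, and their product is $\deg\psi$. Both components are sums of copies of the unique simple $R_j$-module. So the determinant of $\psi$ on the second has absolute value $\delta_j^{r_j/2g_j}$. Since $r_j\ge2ge$, we get
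\[
I(\psi)\ \ge\ \bigl|\det(\psi\mid\Gamma_i\otimes\Q)\bigr|\ =\ \prod_j\delta_j^{\,r_j/2g_j}\ \ge\ (\deg\psi)^e.
\]
This contradicts \eqref{eq:cycle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enlarge $K$ so that ($*$) holds. Apply Proposition \ref{prop:rank} to $\cC_1,\dots,\cC_s$ with $N=2ge$, and then apply Proposition \ref{prop:criterion} over $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irreducible}]
Let $\cA^n$ be the $n$-th fibre power. It is of odd type. If $\cA'$ is isogenous to $\cA^n$ over $U_{\Kb}$, then every composition factor of $\cA'[\ell]$ is isomorphic to $\cA[\ell]$. So $\cA'$ has no non-zero torsion section, and Theorem \ref{thm:main} applies to $\cA^n$.

By Burnside's theorem and Nakayama's lemma, the geometric monodromy spans $\End(T_\ell\cA)$ over $\Z_\ell$. Every stable lattice in $V_\ell\cA\otimes\Q^n$ is therefore of the form $T_\ell\cA\otimes W_\ell$, for a lattice $W_\ell\subset\Q_\ell^n$. It follows that every abelian scheme isogenous to $\cA_L^n$ is $\cA_L\otimes W$ for a lattice $W\subset\Q^n$, and so is isomorphic to $\cA_L^n$.
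\end{proof}

\subsection{Elliptic fibrations}

\begin{proposition}\label{prop:elliptic}
Assume \textup{(H)}. Let $\cE\to U$ be an abelian fibration of relative dimension $1$ with non-constant $j$-invariant.
\begin{enumerate}
\item Over some finite extension, $\cE$ is isogenous to a fibration with the HP.
\item Suppose that the restriction of $j$ to some line meeting $U$ is non-constant and has only simple poles. Then $\cE$ and all its fibre powers have the potential HP.
\end{enumerate}
\end{proposition}

\begin{proof}
Some fibre has a $j$-invariant that is not an algebraic integer, so $\cE$ is of odd type. Let $\Lambda$ be a line meeting $U$ on which $j$ is non-constant.

Any fibration isogenous to $\cE$ gives over $\Lambda$ an elliptic surface with $\chi=\chi(\mathcal O)>0$. A non-zero section $P$ that meets only identity components has height $2\chi+2(P\cdot O)>0$ \cite[Theorem 8.6]{Shioda}, so it is not torsion. Hence $\cE$ has no narrow torsion, and (1) follows from Theorem \ref{thm:main}.

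For (2), take for $\Lambda$ the given line. The local monodromy at a simple pole of $j$ is conjugate to $\pm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Its only eigenline over $\overline{\F}_\ell$ is defined over $\F_\ell$. So if $\cE[\ell]$ were not absolutely irreducible, the map $j\colon\Lambda\to\PP^1$ would factor through $X_0(\ell)$. The cusp of width $\ell$ would then give a pole of $j$ of order divisible by $\ell$, a contradiction. Theorem \ref{thm:irreducible} now applies.
\end{proof}

\begin{corollary}\label{cor:examples}
Assume \textup{(H)}. The following varieties over a number field have the potential HP.
\begin{enumerate}
\item Every smooth Weierstrass fibration $y^2=x^3+ax+b$ over $\PP^m$ with non-constant $j$-invariant, where $a$ and $b$ are forms of degree $4n$ and $6n$.
\item Every variety fibred over a geometrically rational base whose generic fibre is a del Pezzo surface $y^2=x^3+a_4(u,v)x+b_6(u,v)$ of degree $1$ with $a_4\ne0$.
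\item The moduli space $\overline M_{1,n}$, for every $n\ge1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The singular fibres of a smooth Weierstrass surface are of type $\mathrm{I}_1$ or $\mathrm{II}$, so its $j$-invariant has only simple poles. In case (1), Bertini's theorem gives such a surface over a general line.

In case (2), after a finite extension, the anticanonical pencil makes the variety birational to an elliptic fibration with a section over a projective space. A general del Pezzo fibre gives a smooth Weierstrass surface over a line. If $j$ were constant on this line, all singular fibres would have type $\mathrm{II}$, which forces $j=0$ and $a_4=0$.

For (3) we may assume $n\geq 2$. Let $\cE$ be the curve $y^2=x^3+ax+b$ over the $(a,b)$-plane. Its $j$-invariant has simple poles on a general line, so $\cE^{n-1}$ has the potential HP. The map $\cE^{n-1}\dashrightarrow\overline M_{1,n}$ is dominant, and its general fibres are orbits of $\mathbb G_m$.
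\end{proof}

\begin{remark}
The space $\overline M_{1,n}$ has Kodaira dimension $1$ for $n\ge12$ \cite{BF}. The field extension in (3) would be hard to remove. The points $(E,O,P_1,\dots,P_{n-1})$ for which the $P_i$ are dependent in $E(\Q)/2E(\Q)$ form a thin set. So the HP over $\Q$ for all $n$ would imply that the ranks of elliptic curves over $\Q$ are unbounded.
\end{remark}

\subsection{Kummer varieties}

Corvaja and Zannier \cite{CZ} singled out Kummer varieties as a test of their question. Demeio \cite{Demeio} treated the Kummer surface of a product of two elliptic curves of positive rank.

\begin{proposition}\label{prop:kummer}
Assume \textup{(H)}. Let $A$ be an abelian variety over a number field $K$.
\begin{enumerate}
\item Suppose that every simple factor of $A_{\Kb}$ is odd. Then, over some finite extension $L$, there is an abelian variety $A'$ isogenous to $A_L$ such that $A'/\{\pm1\}$ has the HP.
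\item Suppose that $A$ is geometrically simple and has semistable reduction of toric rank $1$ at some place. Suppose also that every $A[\ell]$ is irreducible over the maximal solvable extension of $K$. Then $A/\{\pm1\}$ has the potential HP.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cA\to\mathbb G_m\subset\PP^1$ be the quadratic twist of $A$ by the coordinate $t$. Its total space is $(A\times\mathbb G_m)/\{\pm1\}$. Its geometric monodromy group is $\{\pm1\}$, which preserves every subgroup of $A$. So over any algebraic extension of $K$, the isogeny factors of $\cA$ are the twists of those of $A$. Likewise, every fibration isogenous to $\cA$ is the twist $\cA'$ of an abelian variety $A'$ isogenous to $A$. The fibre at $t=1$ shows that $\cA$ is of odd type.

Inertia at $t=0$ acts by $-1$. So the identity component of the N\'eron fibre of $\cA'$ there is unipotent, and hence torsion-free. Reduction is injective on torsion in characteristic zero, so $\cA$ has no narrow torsion.

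By Theorem \ref{thm:main}, some $\cA'$ has the HP over some $L$. The projection $\cA'\to A'/\{\pm1\}$ has geometrically integral generic fibre. This proves (1).

In case (2), condition ($*$) already holds over $K$. A torus of rank $1$ over a finite field splits over the quadratic extension. So in the proof of Proposition \ref{prop:rank} we may take $b_1=1$, with $k_1$ unramified of $2$-power degree over a completion of $K$. We may then take $K'$ to be a tower of quadratic extensions, so that $L$ lies in the maximal solvable extension of $K$. Every $A[\ell]$ is then irreducible over $L$, which gives $A'\cong A_L$.
\end{proof}

\begin{remark}
The irreducibility condition in (2) holds when $A$ is principally polarized of dimension $g\ge3$ and the Galois image on each $A[\ell]$ contains ${\rm Sp}_{2g}(\F_\ell)$, since these groups are perfect.
\end{remark}

\end{document}
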